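\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\dl{\delta}
\def\dhat{\hat\delta}
\def\ep{\epsilon}
\def\lb{\bar\ell}
\def\CC{\mathcal C}
\def\CH{\mathcal H}
\def\LL{\mathcal L}
\def\TT{\mathcal T}
\def\HH{\mathbb H}
\def\ZZ{\mathbb Z}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Bending laminations give a uniform model]{Bending laminations give a
uniform model for quasi-Fuchsian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quasi-Fuchsian manifold is determined by the two bending laminations of its
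convex core, and when the bending is small it lies near a line of minima. We
describe its geometry for bending of any size. From intersection and twisting
numbers of the laminations we compute the boundary metrics of the core up to
bounded Teichm\"uller distance, and hence the manifold up to a uniformly
bi-Lipschitz map. In particular, the volume of the core is coarsely the
Weil--Petersson distance between two horoballs.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus at least two. Let $\b^+,\b^-$ be
measured laminations which together fill $S$ and have no closed leaf of weight
$\ge\pi$. Bonahon and Otal \cite{BO} showed that these are exactly the pairs
which occur as bending laminations of the convex core of a quasi-Fuchsian,
non-Fuchsian manifold $Q$. Dular and Schlenker \cite{DS} proved Thurston's
conjecture that the pair determines $Q$. These theorems do not say what $Q$
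looks like. That is known in the limit of small bending: by Series \cite{Se},
the manifold bent along $(\ep e^t\b^+,\ep e^{-t}\b^-)$ tends as $\ep\to0$ to
the point $\LL_t$ of Kerckhoff's line of minima \cite{Ke}, whose geometry was
described by Choi, Rafi and Series \cite{CRS1,CRS2}. Here we describe $Q$ for
every pair $\b^\pm$, with errors depending only on $S$.

The description uses two kinds of data; see Section~\ref{s:back} for notation.
First, let $Y\subseteq S$ be a \emph{domain}, that is, an essential connected
subsurface other than an annulus or a pair of pants. Put
\begin{equation}\label{e:e}
 e(s)=\inf_{\g\in\CC(Y)}\big[\,i(\g,\b^+)+s\,i(\g,\b^-)\,\big],\qquad 0\le s\le1 .
\end{equation}
Take the largest $s$ with $e(s)\le1$, or $s=0$ if there is none. Let
$p_Y^+\in\CC(Y)$ realize the infimum for this $s$ within a factor of two.
Define $p_Y^-$ by exchanging $\b^+$ and $\b^-$.

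Second, for a simple closed curve $\a$ put $\dl^\pm=i(\a,\b^\pm)$ and
\[
 \theta=\min\{\dl^+,\dl^-\}\;d_\a(\b^+,\b^-).
\]
If one of the laminations does not cross $\a$, then $\theta$ is instead the
weight of $\a$ in that lamination. Let $B$ be the infimum of
$i(\a+\g,\b^++\b^-)$ over curves $\g$ crossing $\a$. For a fixed large $K$, let
\[
 A=\min\{1,B\}\Big(1+\sum_{Y:\ \a\subset\partial Y}\big[d_Y(p_Y^+,p_Y^-)\big]_K\Big).
\]
Define $\lambda=\lambda(\a)$ to be $0$ if $\theta\ge2\pi$, and otherwise the
unique positive solution of
\begin{equation}\label{e:main}
 \theta+A\lambda=2\arctan\frac{\dl^+}{\lambda}+2\arctan\frac{\dl^-}{\lambda}.
\end{equation}

Write $m^\pm$ for the hyperbolic metrics on the boundary of the convex core,
and $\lb^\pm$ for the minimum of $1$ and the $m^\pm$-length of $\a$. Our main
result is:

\begin{introthm}\label{t:A}
The following hold with constants depending only on $S$.
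\begin{itemize}
\item[(i)] For every domain $Y$, $\ d_Y(m^\pm,p_Y^\pm)\lesssim1$.
\item[(ii)] For every curve $\a$, $\ \lb^\pm\asymp\min\{1,\dl^\pm+\lambda\}$.
\item[(iii)] Suppose $\dl^+\le\dl^-$, the other case being symmetric. Then
$d_\a(m^-,\b^-)\lesssim1/\lb^-$, and
\[
 d_\a(m^+,\b^-)\lesssim1/\lb^+\ \text{ if }\theta<2\pi,\qquad
 d_\a(m^+,\b^+)\lesssim1/\lb^+\ \text{ if }\theta\ge2\pi .
\]
\end{itemize}
\end{introthm}

These estimates form a complete set of coarse coordinates.

\begin{introthm}\label{t:B}
Let $Z^\pm\in\TT(S)$ satisfy {\rm(i)--(iii)} in place of $m^\pm$, with some
constants. Then $Q$ is bi-Lipschitz, respecting markings, to the quasi-Fuchsian
manifold with conformal boundary $(Z^+,Z^-)$. The bi-Lipschitz constant depends
only on $S$ and the given constants.
\end{introthm}

Thus the combinatorial model of Brock, Canary and Minsky \cite{Mi2,BCM} can be
built from the bending laminations alone. For the volume the answer is
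especially simple. Let
$\mathcal B_R(\b)=\{X\in\TT(S):\ell_X(\b)\le R\}$.

\begin{introthm}\label{t:C}
For every sufficiently large $R$, with constants depending only on $S$ and $R$,
\[
 1+\operatorname{vol}(\operatorname{core}Q)\asymp
 1+\sum_Y\big[d_Y(p_Y^+,p_Y^-)\big]_K\asymp
 1+d_{\rm WP}\big(\mathcal B_R(\b^+),\mathcal B_R(\b^-)\big).
\]
\end{introthm}

To compare with earlier work, scale both laminations by $\ep\to0$. Part (i)
then shows that the minimizer in \eqref{e:e} for $s=e^{-2t}$ is coarsely the
projection of $\LL_t$ to $\CC(Y)$. So $m^+$ is found by following the line of
minima, stopping at a time which depends on $Y$. For $\dl^+\le\dl^-$, part (ii)
gives
\[
 \frac1{\min\{1,\ell_{\LL_0}(\a)\}}\asymp
 \max\Big\{\frac{\theta}{\dl^-},\sqrt{\frac{B}{\dl^-}}\Big\},
\]
which is a form of the estimate $\max\{D_t,\sqrt{K_t}\}$ of \cite{CRS1}. For
large bending, \eqref{e:main} detects a transition that is invisible on the
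line of minima. Suppose $\dl^-\ge1$, $A\lesssim1$, and $\dl=\dl^+$ is small.
Then
\[
 \lb^+\asymp
 \begin{cases}
  \pi-\theta, &\theta\le\pi-\sqrt\dl,\\
  \sqrt\dl, &|\theta-\pi|\le\sqrt\dl,\\
  \dl/(\theta-\pi), &\pi+\sqrt\dl\le\theta\le2\pi .
 \end{cases}
\]
This quantifies the role of the weight $\pi$ in \cite{BO}. It also shows that
\eqref{e:main} cannot be replaced by a formula using only the order of
magnitude of $\theta$.

The proof has two main ingredients. The first is the \emph{thickness} of the
convex hull. Where it is small, it satisfies a Harnack inequality and controls
intersection numbers with $\b^++\b^-$. It plays the part of the flat metric in
\cite{CRS1}, and with surgery arguments it gives (i). The second is a
computation with a single support plane in the quotient torus of a short curve.
This yields a complex identity whose imaginary part is \eqref{e:main} up to
errors. To bound those errors we sharpen Minsky's estimate for the shape of the
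torus by a Phragm\'en--Lindel\"of argument. We do not use the uniqueness theorem
of \cite{DS}.

Section~\ref{s:back} collects background and Section~\ref{s:thick} contains the
thickness estimates. We prove (i) in Section~\ref{s:sub}, study short curves in
Section~\ref{s:tube}, and finish the proofs in Section~\ref{s:main}.

\section{Background}\label{s:back}

\subsection*{Notation}
We write $f\lesssim g$, or $f=O(g)$, if $|f|\le Cg$ with $C$ depending only on
$S$ and on constants already fixed. We write $f\asymp g$ if $f\lesssim g$ and
$g\lesssim f$. Put $[x]_K=x$ for $x\ge K$ and $[x]_K=0$ otherwise. Curves are
simple, closed and essential unless we say otherwise. For a curve $\a$, let
$\ell$ be its length in $Q$ and $\ell^\pm$ its length in $m^\pm$. A bar denotes
the minimum with $1$.

\subsection*{Curve graphs and twists}
Let $\CC(Y)$ be the curve graph of a domain $Y$, and $d_Y$ the distance between
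subsurface projections \cite{MM1,MM2}. A hyperbolic metric is projected by means
of a Bers pants decomposition, which we take to contain all its short curves.

For a lamination crossing $\a$, let $\tw_\a$ be its signed twist about $\a$. The
twist of a metric is that of a geodesic orthogonal to $\a$. A Dehn twist changes
$\tw_\a$ by one, and $d_\a(x,y)=|\tw_\a(x)-\tw_\a(y)|$ is defined up to $O(1)$.
Our results hold for any such choice. If a curve $\g$ and a measured lamination
$\mu$ both cross $\a$, counting intersections in a collar gives
\begin{equation}\label{e:twint}
 i(\a,\mu)\,d_\a(\g,\mu)\lesssim i(\g,\mu)+i(\a,\mu).
\end{equation}

\begin{theorem}[Masur--Minsky \cite{MM1}, Bowditch \cite{Bow}]\label{t:bow}
If $u,v\in\CC(Y)$ fill $Y$ and $i(\zeta,u)\,i(\zeta,v)\lesssim i(u,v)$, then
$\zeta$ is within bounded distance of every geodesic from $u$ to $v$.
\end{theorem}

The next statement is a case of Rafi's distance formula.

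\begin{theorem}[\cite{Ra}]\label{t:rafi}
Let $X,Z\in\TT(S)$. Suppose $d_Y(X,Z)\lesssim1$ for all domains $Y$, and
$\lb_X(\a)\asymp\lb_Z(\a)$ and $d_\a(X,Z)\lesssim1/\lb_X(\a)$ for all curves
$\a$. Then $d_{\TT}(X,Z)\lesssim1$. The converse also holds.
\end{theorem}

\subsection*{The convex hull}
Write $Q=\HH^3/\Gamma$. Let $\Lambda$ be the limit set, $\Omega^\pm$ the
components of its complement, and $X^\pm=\Omega^\pm/\Gamma$. Let $\CH$ be the
convex hull of $\Lambda$, with boundary components $\partial^\pm\CH$. We use the
following facts.
\begin{itemize}
\item[(H1)] $d_\TT(m^\pm,X^\pm)\lesssim1$ (Sullivan; see \cite{EM}).
\item[(H2)] A unit geodesic arc in $\partial^\pm\CH$ has bounded bending. Hence
$\dl^\pm\lesssim\ell^\pm$ and $\ell_{m^\pm}(\b^\pm)\lesssim1$ \cite{EM,Bri}.
\item[(H3)] The support planes along a geodesic arc in $\partial^\pm\CH$ form a
continuous path. As long as they all meet the first one, the bending is at most
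the angle between the first and the last. Parametrized by bending, their unit
normals in $\mathbb R^{3,1}$ have as velocity the unit vector tangent to the
support plane and normal to the bending line \cite{EM}.
\item[(H4)] $m^\pm$ and $\b^\pm$ vary continuously with $Q$ \cite{KS}. The map
$Q\mapsto(m^+,\b^+)$ is open, by Thurston's parametrization of projective
structures; see \cite{Du}.
\end{itemize}

\subsection*{Short curves in $Q$}
For a curve $\a$ with complex length $L$, put
\begin{gather*}
 \Sigma=\sum_{Y:\ \a\subset\partial Y}[d_Y(X^+,X^-)]_K,\qquad
 \tau=\tw_\a(X^-)-\tw_\a(X^+),\\
 \omega_0=\tau+i\big(1+\Sigma+1/\lb^++1/\lb^-\big).
\end{gather*}
Here $K$ is any sufficiently large threshold. By the counting arguments of
\cite[\S9]{Mi2}, changing $K$ changes $1+\Sigma$ by a bounded factor. The next
result combines \cite[Theorem 9.1]{Mi2} with the Short Curve and Length Bound
Theorems of \cite{Mi2,BCM}.

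\begin{theorem}\label{t:minsky}
There is $\ep_0>0$ with the following property. If $\ell\le\ep_0$, then
$2\pi i/L$ is within bounded hyperbolic distance of $\omega_0$ in the upper
half-plane. If $\ell>\ep_0$, then $|\omega_0|\lesssim1$. In particular,
\begin{equation}\label{e:minsky}
 1+\Sigma+d_\a(m^+,m^-)\lesssim1/\lb .
\end{equation}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{BBCM}}]\label{t:bbcm}
If $d_Y(X^+,X^-)$ is sufficiently large, then every point of a geodesic in
$\CC(Y)$ between the projections of $X^+$ and $X^-$ is within bounded distance
of a curve of $\CC(Y)$ whose length in $Q$ is bounded.
\end{theorem}

\section{The thickness estimates}\label{s:thick}

We begin with the familiar fact, used for instance in \cite{Se}, that a curve
which is bent very little is nearly geodesic.

\begin{lemma}\label{l:straight}
If $\eta=\dl^+/\lb^+$ is sufficiently small, then a lift to $\partial^+\CH$ of
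the $m^+$-geodesic $\a$ is $(1+O(\eta))$-bi-Lipschitz in $\HH^3$ and lies within
Hausdorff distance $O(\eta)$ of the axis. The same holds for $m^-$. For every
curve,
\begin{equation}\label{e:lpm}
 \lb^\pm\asymp\min\{1,\ell+\dl^\pm\}.
\end{equation}
\end{lemma}

\begin{proof}
Every unit subarc of the lift has total curvature at most $2\eta$, and the first
assertion is the standard stability of such paths. In \eqref{e:lpm}, the bound
$\gtrsim$ follows from (H2). For $\lesssim$, either $\eta\gtrsim1$, or the first
assertion gives $\ell^\pm\lesssim\ell$.
\end{proof}

The \emph{thickness} at $x\in\CH$ is
$h(x)=d(x,\partial^+\CH)+d(x,\partial^-\CH)$.

\begin{lemma}\label{l:harnack}
There is $h_0>0$ such that the following hold for points of $\CH$.
\begin{itemize}
\item[(a)] If $e^{d(x,y)}h(x)\le h_0$, then $h(y)\lesssim e^{d(x,y)}h(x)$.
\item[(b)] If $h(x)\le h_0$, then geodesic arcs in $\partial^\pm\CH$ of length
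at most $4$ which pass within distance $1$ of $x$ have bending $O(h(x))$.
\item[(c)] If $\g\in\Gamma$ and $x_0,\dots,x_k=\g x_0$ satisfy $h(x_j)\le h_0$
and $d(x_j,x_{j+1})\le1$, then $i(\g,\b^++\b^-)\lesssim\sum_jh(x_j)$.
\end{itemize}
\end{lemma}

\begin{proof}
Use Klein coordinates centred at $x$, and put $h=h(x)$. The support planes at
the nearest points of $\partial^+\CH$ and $\partial^-\CH$ cut off half-spaces
with disjoint interiors, since their discs at infinity lie in $\Omega^+$ and
$\Omega^-$. Both planes pass within $h$ of the origin. So after a rotation,
$\CH$ lies in a horizontal slab of width $O(h)$. The curve $\Lambda$ separates
the poles. Hence, over the horizontal disc of radius $(1-O(h^2))^{1/2}$, the
hull is the region between a concave graph in $\partial^+\CH$ and a convex graph
in $\partial^-\CH$.

A vertical segment of Euclidean length $O(h)$ at hyperbolic distance $r$ from
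the origin has hyperbolic length $O(e^rh)$. This gives (a). Within distance $10$
of the origin, both graphs have gradient $O(h)$ by convexity. The support planes
of either graph therefore meet one another at angles $O(h)$, and (H3) gives (b).
For (c), join the points of $\partial^\pm\CH$ nearest to successive $x_j$ by
geodesic arcs and apply (b).
\end{proof}

\begin{lemma}\label{l:twist}
Let $\a$ be a curve with $\dl^+\le\dl^-$.
\begin{itemize}
\item[(a)] $\theta\lesssim B$ and $\min\{1,B\}\lesssim\dl^-/\lb^{\,2}$.
\item[(b)] Let $I$ be an arc in $m^\pm$ of length $r\le1$, orthogonal to $\a$ at
its midpoint. If $\dl^\pm>0$, then
\[
 \dl^\pm d_\a(m^\pm,\b^\pm)\le\b^\pm(I)+C(r)\,\dl^\pm/\lb^\pm .
\]
In particular $d_\a(m^\pm,\b^\pm)\lesssim1/\dl^\pm+1/\lb^\pm$.
\item[(c)] $d_\a(m^-,\b^-)\lesssim1/\lb^-$.
\end{itemize}
\end{lemma}

\begin{proof}
We first note a consequence of Lemma~\ref{l:straight}. If $\dl^-/\lb$ is small,
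then $\lb^\pm\asymp\lb$, and $h\lesssim\dl^-/\lb$ along both boundary
representatives of $\a$.

(a) The first bound follows from \eqref{e:twint} if $\dl^+>0$, and is clear if
$\dl^+=0$. For the second we may assume that $\dl^-/\lb^{\,2}$ is small. There
is a curve $\g$ crossing $\a$ which is represented on $m^+$ by at most two
orthogonal passages through the collar of $\a$, together with arcs of bounded
length. (If $\a$ is not short, $\g$ has bounded length.) The collar has
half-width $\log(1/\lb)+O(1)$. Summing Lemma~\ref{l:harnack}(a) along $\g$ and
applying Lemma~\ref{l:harnack}(c) gives
$i(\g,\b^++\b^-)\lesssim\dl^-/\lb^{\,2}$.

(b) A leaf with twist $n$ projects to a segment of length $|n|\ell^\pm$ on a
lift of $\a$. It stays within $r/2$ of that lift over all but a length $C(r)$ of
this segment. So it crosses at least $|n|-C(r)/\lb^\pm$ translates of $I$, after
enlarging $C(r)$. Now integrate over the leaves crossing $\a$. The last
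assertion follows from (H2).

(c) If $\dl^-\gtrsim\lb$, then $\dl^-\gtrsim\lb^-$ by \eqref{e:lpm}, and we use
(b). Otherwise Lemma~\ref{l:harnack}(b) gives $\b^-(I)\lesssim\dl^-/\lb$, and we
use (b) again.
\end{proof}

The next lemma says that $\partial^+\CH$ cannot fold back onto itself in its
thick part.

\begin{lemma}\label{l:fold}
For all $R,\ep>0$ there is $\eta>0$ such that the following hold.
\begin{itemize}
\item[(a)] Suppose two non-commuting elements of $\Gamma$ move $x\in\HH^3$ by at
most $R$. Then, in the visual metric from $x$, $\Omega^+$ does not contain the
complement of the $\eta$-neighbourhood of a round circle.
\item[(b)] A geodesic arc of length $\eta$ centred in the $\ep$-thick part of
$m^+$ has bending at most $\pi-\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose this fails for $\Gamma_n$ with $\eta_n\to0$ and $x$ fixed. After
passing to a subsequence, the two elements $f_n,g_n$ converge to generators of a
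non-elementary group \cite{Jo}. The sets $\Lambda_n$ converge to a connected
invariant subset of a circle, which must therefore be the whole circle.

Choose points $z,z'$ in the two complementary discs. The squares of the limiting
elements preserve each disc, and compact subsets of the discs eventually lie in
$\Omega_n^+$. So $f_n^2$ and $g_n^2$ move both $z$ and $z'$ a bounded distance
in the Poincar\'e metric of $\Omega_n^+$. These elements do not commute, so by
the Margulis lemma the distance from $z$ to $z'$ is bounded. But every path from
$z$ to $z'$ crosses the circle, and so passes close to $\Lambda_n$. By Koebe's
theorem the distance tends to infinity, a contradiction.

(b) Otherwise (H3) gives two support planes along the arc which meet at exterior
angle at least $\pi-\eta$. Seen from the midpoint of the arc, their discs cover
the complement of an $O(\eta)$-neighbourhood of a great circle. For small $\eta$
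this contradicts (a), since a thick point carries two non-commuting loops of
bounded length.
\end{proof}

\section{Subsurfaces and their stopping times}\label{s:sub}

Fix a domain $Y$, and realize curves and laminations as geodesics in an
auxiliary metric. A \emph{segment} is a subarc, contained in $Y$, of a simple
closed geodesic. A graph in $Y$ \emph{carries} a curve if the curve is homotopic
to a loop using each edge at most twice.

\begin{lemma}\label{l:surgery}
\begin{itemize}
\item[(a)] A connected graph in $Y$ containing an essential non-peripheral loop
carries a curve of $\CC(Y)$.
\item[(b)] If a segment $x$ crosses a subarc $y$ of a curve of $\CC(Y)$ at least
three times, then $x\cup y$ carries a curve of $\CC(Y)$.
\item[(c)] Let $\mu$ be a sum of two measured laminations, and suppose that
$e=\inf_{\CC(Y)}i(\cdot,\mu)>0$. For a segment $x$ and $\g\in\CC(Y)$,
\[
 |x\cap\g|\lesssim\big(1+\mu(x)/e\big)\,i(\g,\mu)/e .
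\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) If the graph does not fill $Y$, take a non-peripheral boundary curve of the
subsurface it fills. If it does, delete non-separating edges until it first
fails to fill. It then fills $Y$ cut along a curve or an essential arc, and this
subsurface has a non-peripheral boundary curve.

(b) Otherwise, by (a), $x\cup y$ lifts to the annular cover of a component of
$\partial Y$, or to $\HH^2$. In the annular cover, the geodesic containing $y$
is simple and misses the core. Its lifts to $\HH^2$ bound disjoint half-planes,
and a geodesic crosses at most two of these lifts. In either case $x$ and $y$
cross at most twice.

(c) Cut $x$ into $O(1+\mu(x)/e)$ open arcs, and $\g$ into $O(i(\g,\mu)/e)$ open
arcs, each of measure a small fixed fraction of $e$. By (b) and the definition
of $e$, two such arcs cross at most twice.
\end{proof}

The surgeries in the next proof are related to the bicorn curves of \cite{PS}.

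\begin{lemma}\label{l:between}
Let $\mu=\mu^++\mu^-$ and $e$ be as in Lemma~\ref{l:surgery}(c). Suppose that
$\g,u,v\in\CC(Y)$ and that $i(\g,\mu)$, $i(u,\mu^+)$ and $i(v,\mu^-)$ are all
$O(e)$. Then $\g$ is within bounded distance of a geodesic from $u$ to $v$.
\end{lemma}

\begin{proof}
Let $N$ be a large constant, to be chosen below. We may assume $i(v,\g)>N$. Take
a subarc $y\subset v$ crossing $\g$ exactly $N$ times, and put $k=|u\cap y|$. If
$k\le2$, set $x=\zeta_0=u$. Otherwise, choose a subarc $x\subset u$ containing
exactly three points of $u\cap y$, with $|x\cap v|\lesssim i(u,v)/k$; this is
possible by averaging. Let $\zeta_0\in\CC(Y)$ be carried by $x\cup y$. Then
$i(\zeta_0,u)\lesssim k$ and $i(\zeta_0,v)\lesssim i(u,v)/k$. By
Theorem~\ref{t:bow}, $\zeta_0$ is near a geodesic from $u$ to $v$. (If $u$ and
$v$ do not fill $Y$, then $d_Y(\zeta_0,u)\le2$.) It remains to bound
$d_Y(\g,\zeta_0)$.

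Take $y'\subset y$ disjoint from $x$ and crossing $\g$ at least $N/4-1$ times.
Suppose three of these crossings lie in one component $J$ of $\g\setminus x$.
Then $J\cup y'$ carries a curve $\zeta\in\CC(Y)$ disjoint from $x$. Both
$i(\zeta,\g)$ and $i(\zeta,\zeta_0)$ are $O(N)$, and we are done.

So suppose that $y'$ crosses each component of $\g\setminus x$ at most twice. By
an Euler characteristic count, the components of $Y\setminus(\g\cup x)$ which
are not rectangles have boundedly many sides in total. Hence $y'$ has a subarc
$y''$ which crosses $\g$ at least $cN$ times and passes only through rectangles,
each at most twice. Here $c>0$ is independent of $N$. Thus $y''$ is homotopic
rel endpoints to a path which covers $x$ boundedly many times, together with two
subarcs of $\g$. It follows that $\mu^+(y'')\lesssim e$. Also
$\mu^-(y'')\le i(v,\mu^-)\lesssim e$. Lemma~\ref{l:surgery}(c) now bounds
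$|y''\cap\g|$ independently of $N$, which is a contradiction for large $N$.
\end{proof}

The function $e(s)$ of \eqref{e:e} is continuous and non-decreasing. It is
positive for $s>0$, because $\b^\pm$ fill. For a constant $\kappa\in(0,1]$,
define $p(\kappa)$ in the same way as $p_Y^+$, with the threshold $1$ replaced
by $\kappa$. If the values of $s$ for $\kappa$ and for $1$ differ, then both
$p(\kappa)$ and $p_Y^+$ realize the infimum for the smaller value within a
factor $2/\kappa$. So in all cases Lemma~\ref{l:surgery}(c) gives
$d_Y(p(\kappa),p_Y^+)\lesssim1$, with a constant depending on $\kappa$.

\begin{lemma}\label{l:geod}
Let $P^\pm$ be pants decompositions of $S$ with $i(P^\pm,\b^\pm)\lesssim1$. If
$e(0)\ge\kappa$, then $d_Y(p(\kappa),P^+)\lesssim1$. If $e(1)\ge\kappa$, then
$p(\kappa)$ is within bounded distance of a geodesic between the projections of
$P^+$ and $P^-$.
\end{lemma}

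\begin{proof}
Put $\g=p(\kappa)$, and let $x^\pm$ be an essential component of $P^\pm\cap Y$.
If $e(0)\ge\kappa$, apply Lemma~\ref{l:surgery}(c) to $x^+$ and $\g$. Otherwise
$e(s)=\kappa$ at the parameter $s$ which defines $\g$. Put $\mu^+=\b^+$ and
$\mu^-=s\b^-$.

If $|x^+\cap\g|\le2$, let $u=\g$. Otherwise let $u$ be carried by $x^+$ together
with a subarc of $\g$ crossing it exactly three times. Then
$d_Y(u,P^+)\lesssim1$ and $i(u,\mu^+)\lesssim1$. Construct $v$ from $x^-$ in the
same way, and apply Lemma~\ref{l:between}.
\end{proof}

We also need a variant of the coarse Lipschitz property of Minsky's projection
by pleated surfaces \cite{Mi1,Mi2}. The variant allows one of the surfaces to be
the boundary of the core.

\begin{lemma}\label{l:pleat}
There is $\eta_1>0$ with the following property. Let $x$ be a curve of $\CC(Y)$,
or an essential arc of $Y$ spun around $\partial Y$. Suppose the components of
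$\partial Y$ have length at most $\eta_1$ in $Q$, and let $\sigma'$ be a pleated
surface realizing $x\cup\partial Y$. Let $\sigma$ be either another such
surface, or $m^+$. In the latter case assume that $x$ is a curve whose lift to
$\partial^+\CH$ is $(1+\eta_1)$-bi-Lipschitz and $\eta_1$-close to its axis. Then
$d_Y(\sigma,\sigma')\lesssim1$.
\end{lemma}

\begin{proof}
By an observation of Thurston (see \cite{Mi1}), there is $\ep>0$ such that the
thick part of any pleated surface maps into the $2\ep$-thick part of $Q$. Take
$\eta_1\ll\ep$. The \emph{weight} of a subarc of $x$ is the length of the part
of its realization in the $\ep$-thick part of $Q$. Let $P,P'$ be Bers
decompositions of $\sigma,\sigma'$. Between consecutive crossings of $P$ or of
$P'$, the leaf $x$ spends a definite time in the thick part of the surface. So a
subarc of weight $W$ crosses them $O(1+W)$ times. If $x$ has bounded total
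weight, we are done.

Otherwise take a subarc of large but bounded weight. Apply the pigeonhole
principle in the product of the unit tangent bundles of $\sigma$ and $\sigma'$.
We find two points of this subarc, at least $1$ apart along $x$ and both in the
$\ep$-thick part of $Q$, whose tangent vectors are $\eta_1$-close on both
surfaces. Closing up the arc between them on each surface gives elements
$g,g'\in\Gamma$. The element $g^{-1}g'$ moves an $\ep$-thick point by
$O(\eta_1)$, so $g=g'$.

On $\sigma'$ the closing arc misses $\partial Y$, and the geodesic of $g$ passes
through a point of definite injectivity radius. Thus $g$ is an essential
non-peripheral loop in $Y$, possibly not simple. It has bounded intersection
with both $P$ and $P'$. By Lemma~\ref{l:surgery}(a), so does some curve of
$\CC(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}(i)]
By symmetry we need only treat $m^+$. Fix a small $\kappa$ and put
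$\g=p(\kappa)$. We must bound $d_Y(\g,m^+)$. Let $P^\pm$ be Bers decompositions
of $m^\pm$, so that $i(P^\pm,\b^\pm)\lesssim1$ by (H2). If $e(0)\ge\kappa$, then
Lemma~\ref{l:geod} gives the bound. We may therefore assume that
$i(\g,\b^+)\le2\kappa$. We may also assume that $\g\notin P^+$, so that
$\ell^+(\g)\gtrsim1$. Lemma~\ref{l:straight} then applies to $\g$ with
$\eta\lesssim\kappa$, and in particular $\ell(\g)\gtrsim1$.

\emph{Case 1: $e=e(1)\le\kappa$.} Here $i(\g,\b^++\b^-)\le2e$, so $h\lesssim e$
along the $m^+$-geodesic $\g$. Let $\zeta$ be a curve of $P^+$ crossing $\g$. By
Lemma~\ref{l:harnack}(a) and (c), $i(\zeta,\b^++\b^-)\lesssim e$. By
Lemma~\ref{l:surgery}(c), a component of $\zeta\cap Y$ crosses $\g$ boundedly
many times. This gives the bound.

\emph{Case 2: $e(1)>\kappa$.} By Lemma~\ref{l:geod}, $\g$ is near a geodesic
between the projections of $m^+$ and $m^-$. So we may assume that
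$d_Y(m^+,m^-)$ is large. Then $\partial Y$ is very short in $Q$, by
\eqref{e:minsky}. Theorem~\ref{t:bbcm} gives $\zeta\in\CC(Y)$ of bounded length
in $Q$ with $d_Y(\g,\zeta)\lesssim1$.

Choose a sequence $\g=x_0,\dots,x_k=\zeta$ of curves and spun arcs in $Y$, with
$k$ bounded and consecutive terms disjoint. Let $\sigma_j$ be a pleated surface
realizing $\partial Y\cup x_j\cup x_{j+1}$. Lemma~\ref{l:pleat} bounds
$d_Y(m^+,\sigma_0)$ and each $d_Y(\sigma_j,\sigma_{j+1})$. Since $\zeta$ has
bounded length on $\sigma_{k-1}$, we get $d_Y(m^+,\zeta)\lesssim1$.
\end{proof}

By (i) and the remark on thresholds in Section~\ref{s:back}, replacing the sum
in the definition of $A$ by $\Sigma$ changes $A$ by a bounded factor. The right
side of \eqref{e:main} is decreasing, so $\lambda$ changes by at most the same
factor. From now on we take $A=\min\{1,B\}(1+\Sigma)$.

\section{Margulis tubes that reach the boundary}\label{s:tube}

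In this section $\ell^+$ is small. Let $\a$ act by $z\mapsto e^Lz$, so that
$\Lambda\setminus\{0,\infty\}$ consists of two arcs $\Lambda_1,\Lambda_2$. The
annuli $\Omega^\pm/\langle\a\rangle$ have moduli $M^\pm=\pi/\ell_{X^\pm}(\a)$.
They embed disjointly in the torus $\mathbb C^*/\langle\a\rangle$; compare
\cite{Mc2}. In the coordinate $w=(\log z)/L$ this torus is
\[
 \mathbb C/(\ZZ+\omega\ZZ),\qquad\omega=2\pi i/L,
\]
where we choose the branch $L=\ell+i\phi$ so that the annuli have period $1$.
Then $\im\omega\ge M^++M^-$, so $|L|\lesssim\ell^+$. After a reflection we may
assume $\phi\ge0$. Label the arcs so that, moving upwards in the $w$-plane, one
meets $\Lambda_1,\Omega^+,\Lambda_2,\Omega^-$ in this order. Orient twists so
that moving the $\Lambda_2$-endpoint of a leaf by $+1$ increases its twist.

Theorem~\ref{t:minsky} determines $\omega$ only up to an error comparable to
$\im\omega$. We need an error independent of $M^\pm$.

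\begin{lemma}\label{l:omega}
We have $\omega=\tau+i(M^++M^-)+O(1+\Sigma)$. Moreover
$\im\omega-M^+-M^-\ge c\Sigma-C$ for constants $c,C>0$.
\end{lemma}

\begin{proof}
Fix a large $y_0$. Suppose the collar of $\a$ in $X^\pm$ has modulus greater
than $2y_0$; we may assume this for $X^+$. Then $X^\pm$ is obtained from a
surface on which $\a$ has length $\asymp1$ by inserting a flat cylinder of
circumference $1$, height $\im\zeta^\pm$ and shift $\re\zeta^\pm$. Here
$\im\zeta^\pm=M^\pm+O(1)$ and $\im\zeta^\pm\ge y_0$. If the collar in $X^-$ is
smaller, keep $X^-$ fixed and omit $\zeta^-$ below.

Now let $\zeta^\pm$ range over the upper half-plane. This gives a holomorphic
family of quasi-Fuchsian groups. Throughout it, $1+\Sigma$ changes by a bounded
factor, and $\tau=\tau_0+\re(\zeta^++\zeta^-)+O(1)$ for a real constant
$\tau_0$. The function
\[
 g=\omega-\zeta^+-\zeta^--\tau_0
\]
is holomorphic. It has $\im g\ge0$, because the inserted cylinders embed
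disjointly in the torus. So $g$ grows at most polynomially in each variable on
$\im\zeta^\pm\ge y_0$.

Where $\im\zeta^\pm=y_0$, the curve $\a$ has length $\asymp1$ on the varying
surfaces and length at most $\ep_0$ in the manifold. There
Theorem~\ref{t:minsky} gives $|g|\lesssim1+\Sigma$ and $\im g\ge c\Sigma-C$.
(Our orientation of twists agrees with the one in that theorem. Otherwise
$g+2\zeta^+$ would be bounded on a line, hence on a half-plane, contradicting
$\im g\ge0$.) By the Phragm\'en--Lindel\"of principle, applied to one variable
at a time, both bounds persist for $\im\zeta^\pm\ge y_0$.
\end{proof}

For $\dhat\in(\phi,\infty]$ define $q(\dhat)\in\mathbb C$ by
\begin{equation}\label{e:q}
 L\,q(\dhat)=-\artanh\frac{\phi}{\dhat}
 +i\Big(\frac\pi2-\arctan\frac{\dhat}{\ell}\Big).
\end{equation}
In particular $q(\infty)=0$.

\begin{lemma}\label{l:disc}
Suppose $\dl^+>0$. There is $\dhat^+>\phi$ with
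$\dhat^+=\dl^+\big(1+O((\ell^+)^2)\big)$ such that the following hold for
$q=q(\dhat^+)$, after a translation of $w$.
\begin{itemize}
\item[(a)] The strip $|\im w|\le\im q-C\dl^+$ maps into $\Omega^+$.
\item[(b)] Some leaf of $\b^+$ has endpoints $w_1\in\Lambda_1$ and
$w_2\in\Lambda_2$ within $O(1)$ of $-q$ and $q$. Their imaginary parts are
within $O(\dl^+)$ of $-\im q$ and $\im q$.
\item[(c)] $2\im q=M^++O(1)$, and $\tw_\a(\b^+)-\tw_\a(X^+)=2\re q+O(1)$.
\end{itemize}
If $\ell^-$ is small, the same holds on the other side, with the sign of the
twist in {\rm(c)} reversed.
\end{lemma}

\begin{proof}
Take a leaf crossing $\a$ and a support plane containing it, with disc
$D\subset\Omega^+$. The closure of $D$ contains neither $0$ nor $\infty$.
Otherwise a ray of the lift of $\a$ would lie in the support plane, and $\dl^+$
would vanish. After rescaling, and writing $z=e^{r+it}$, we have
\[
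 D=\{F>0\},\qquad F=\cosh d\,\cos t-\sinh d\,\cosh r,
\]
where $d>0$ is the distance from the plane to the axis. Define $\dhat=\dhat^+$ by
\[
 \dhat^2=\phi^2\cosh^2d+\ell^2\sinh^2d=|L|^2\cosh^2d-\ell^2 .
\]
The unit normals $n,n'\in\mathbb R^{3,1}$ of $D$ and $\a D$ satisfy
$\langle n,n'\rangle=\cosh^2d\cos\phi-\sinh^2d\cosh\ell$. Hence
$\langle n'-n,n'-n\rangle=\dhat^2(1+O(|L|^2))$.

On the other hand, by (H3), $n'-n=\int_0^{\dl^+}v(s)\,ds$ for unit vectors
$v(s)$. The leaves involved are disjoint and meet an arc of length $\ell^+$, and
their support planes differ by $O(\dl^+)=O(\ell^+)$. So in a frame at a point of
this arc, the $v(s)$ differ by $O(\ell^+)$. Being unit vectors, they satisfy
$\langle v(s),v(s')\rangle=1+O((\ell^+)^2)$. Integrating gives the estimate for
$\dhat$.

On $\partial D$, in the coordinates $(r,t)$, we have $|\nabla F|=1$ and
$\operatorname{Hess}F=-\sinh d\cosh r\cdot\mathrm{Id}$. Thus in the $w$-plane
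$D$ is convex, and its boundary has curvature
\[
 |L|\sinh d\,\cosh r\le|L|\cosh d=(\dhat^2+\ell^2)^{1/2}\lesssim\ell^+ .
\]
At the highest point of $D$ the vector $\nabla F$ is orthogonal to
$(\ell,\phi)$. This gives
\[
 \sinh d\,\sinh r=-\phi/|L|,\quad\cosh d\,\sin t=\ell/|L|,\quad
 \sinh d\,\cosh r=\cosh d\,\cos t=\dhat/|L| .
\]
So the highest point is $q$, and by symmetry the lowest is $-q$. Within bounded
distance of $\pm q$ the curvature is $\asymp\dhat$.

Since the curvature is small everywhere, $D$ contains a large round disc tangent
at any given boundary point. So a horizontal chord of length at most $1$ cuts
off a cap of bounded diameter around $q$ or $-q$, and this cap has height
$O(\dhat)$. The translates $D+k$, $k\in\ZZ$, lie in $\Omega^+$ and cover the
strip between the two chords of length $1$. This proves (a). The endpoints $w_j$
of the leaf lie on $\partial D$, and $w_j\pm1\notin D$. So the chords through
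them have length at most $1$, which proves (b).

The modulus estimate in (c) follows from (a), (b) and Teichm\"uller's modulus
theorem. By Koebe distortion, the uniformization of $\Omega^+/\langle\a\rangle$
by a flat cylinder is within $O(1)$ of a translation on $|\im w|\le\im q-1$.
Each $w_j$ is joined to this strip by a bounded piece of a radius of a disc
inscribed in $D$. Such a piece is a uniform quasi-geodesic of $\Omega^+$ along
which the displacement of $\a$ is bounded below, so it contributes bounded
twist. The twist of the leaf relative to $X^+$ is therefore
$\re(w_2-w_1)+O(1)$.
\end{proof}

We now combine the two sides. Write $a_+=\max\{a,0\}$.

\begin{proposition}\label{p:tube}
Fix a sufficiently small $\ep_1>0$. There is $\ep>0$ such that the following
holds when $0<\dl^+\le\dl^-$ and $\ell+\dl^+\le\ep$. There are real numbers
$T,a$ and numbers $\dhat^\pm\in(\phi,\infty]$ with
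\begin{gather}
 L(T+ia)=2\sum_\pm\Big(\artanh\frac{\phi}{\dhat^\pm}
   +i\arctan\frac{\dhat^\pm}{\ell}\Big),\label{e:tube}\\
 \dhat^+=\dl^+\big(1+O((\ell+\dl^+)^2)\big),\qquad
 |T|=d_\a(\b^+,\b^-)+O(1+|a|).\label{e:err}
\end{gather}
Moreover:
\begin{itemize}
\item[(I)] If $\dl^-\le\ep_1$, then $\dhat^-=\dl^-\big(1+O((\ell+\dl^-)^2)\big)$
and
\[
 a\ge-C\dl^-,\qquad|a|\lesssim A\lesssim a_++\min\{1,\dl^-/\ell^2\}.
\]
In this case all constants are independent of $\ep_1$.
\item[(II)] If $\dl^->\ep_1$, then $\dhat^-=\infty$ and $a\asymp A\gtrsim1$.
\end{itemize}
\end{proposition}

\begin{proof}
In case (I), apply Lemma~\ref{l:disc} on both sides. In case (II), apply it on
the $+$ side and set $\dhat^-=\infty$. Put $q^\pm=q(\dhat^\pm)$ and define
\[
 T+ia=\omega-2q^+-2q^- .
\]
Then \eqref{e:tube} is immediate from \eqref{e:q}. In case (II) we have
$\ell^-\gtrsim1$, so $M^-\lesssim1$. Also $d_\a(X^-,\b^-)\lesssim1$, by
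Lemma~\ref{l:twist}(c) and (H1). So Lemma~\ref{l:disc}(c) holds for $q^-$ in
both cases. Together with Lemma~\ref{l:omega}, this gives
\[
 1+|a|\asymp1+\Sigma,\qquad T=\tw_\a(\b^-)-\tw_\a(\b^+)+O(1+\Sigma),
\]
and \eqref{e:err} follows.

\emph{Case (I).} The two strips of Lemma~\ref{l:disc}(a) are disjoint in the
torus, so $a\ge-C\dl^-$. The upper bound on $A$ follows from
$1+\Sigma\asymp1+|a|$ and Lemma~\ref{l:twist}(a). Since $\dl^-\le B$, to prove
$|a|\lesssim A$ it remains to show that $\min\{1,a\}\lesssim B$. We may assume
that $B$ is small.

By Lemma~\ref{l:disc}(b), one of the arcs $\Lambda_j$ has vertical extent at
least $a/2-O(\dl^-)$. Choose $\g$ crossing $\a$ with $i(\g,\b^++\b^-)\le2B$. It
is long on both boundary components, so $h\lesssim B$ along its axes by
Lemma~\ref{l:straight}. One axis has an endpoint $\xi\in\Lambda_j$. Its other
endpoint is on the other arc, and so is far from $\xi$ in the torus. Hence this
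axis contains a point $x$ whose visual metric is comparable to $|dw|$ on the
disc $\Delta=\{|w-\xi|\le10\}$.

As in Lemma~\ref{l:harnack}, there are support discs $D^\pm\subset\Omega^\pm$
such that every point of $\Lambda$ is within $O(B)$ of both, in this visual
metric. They omit $0$ and $\infty$, so they meet $\Delta$ in disjoint convex
sets. A line separating these sets passes within $O(B)$ of every point of
$\Lambda$ in $|w-\xi|\le5$. This includes $\xi$ and $\xi+1$, so the line has
slope $O(B)$. As $\Lambda_j$ is connected and periodic, its vertical extent is
$O(B)$. This proves $a\lesssim B$.

\emph{Case (II).} Here $B\ge\ep_1$, so $A\asymp1+\Sigma\asymp1+|a|$. It suffices
to show that $a\gtrsim1$. By Lemma~\ref{l:disc}(a), the complement of $\Omega^+$
in the torus lies in a horizontal band of width $a+O(\dl^+)$ containing $w_2$.
Let $z_2=e^{Lw_2}$, and let $x$ be the point at height $|Lz_2|$ above $z_2$.

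The element $\a$ moves $x$ a bounded distance, and its non-trivial powers move
$x$ a definite distance. Also, $x$ is within bounded distance of a point $y$ on
the leaf of Lemma~\ref{l:disc}(b). Either $y$ is in the thick part of $m^+$, or
it carries a very short loop, which cannot be a power of $\a$. In both cases two
non-commuting elements move $x$ a bounded distance. Seen from $x$, the band lies
within $a_++o(1)$ of a round circle, up to a bounded factor, as $\ep\to0$.
Lemma~\ref{l:fold}(a) now gives $a\gtrsim1$.
\end{proof}

\section{The Main Theorem}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{t:A}(ii)]
Assume $\dl^+\le\dl^-$. By \eqref{e:lpm}, it suffices to prove
\begin{equation}\label{e:goal}
 \min\{1,\dl^++\lambda\}\asymp\min\{1,\dl^++\ell\}.
\end{equation}

We may assume $\dl^+>0$. Indeed, by (H4) a manifold with $\dl^+=0$ is a limit of
manifolds with $0<\dl^+<\dl^-$. Along such a sequence $\ell$, $\dl^\pm$ and $B$
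converge, and $1+\Sigma$ changes by a bounded factor. The numbers $\theta$
converge to the weight of $\a$ in $\b^+$, by continuity of the Dehn--Thurston
twist coordinate. So \eqref{e:goal} passes to the limit.

Put $f_\pm(x)=2\arctan(\dl^\pm/x)$. Then $\lambda\le x$ whenever
$\theta+Ax\ge f_+(x)+f_-(x)$, and $\lambda\ge x$ whenever the reverse inequality
holds. When Proposition~\ref{p:tube} applies, write
$\hat f_\pm=2\arctan(\dhat^\pm/\ell)$ and $\rho^\pm=\artanh(\phi/\dhat^\pm)$.
The imaginary and real parts of \eqref{e:tube} are
\begin{equation}\label{e:parts}
 \phi T+\ell a=\hat f_++\hat f_-,\qquad\ell T-\phi a=2\rho^++2\rho^- .
\end{equation}
We will also use the following consequence of Lemma~\ref{l:twist}(a): if
$\theta$ is bounded, then $\theta\lesssim A$.

\subsection*{Upper bound}
We may assume that $\theta<2\pi$ and $\ell_1:=\ell+\dl^+\le\ep$. Since
$\phi<\dhat^+$, \eqref{e:err} gives
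\[
 \phi T\le\dhat^+|T|\le\theta+C\ell_1^2\theta+C\dl^+(1+|a|).
\]
As $\theta$ and $|a|$ are $O(A)$, the first equation in \eqref{e:parts} gives
\[
 \hat f_++\hat f_-\le\theta+C\dl^++C\ell_1A .
\]
Let $x=k\ell_1$ with $k\ge\max\{8,C\}$. Then $\hat f_-\ge f_-(x)$. For small
$\ep$ we also have
\[
 \hat f_+-f_+(x)\ge2\arctan\frac{\dl^+}{2\ell_1}-\frac{\dl^+}{4\ell_1}
 \ge\frac{\dl^+}{2\ell_1}\ge C\dl^+ .
\]
Hence $f_+(x)+f_-(x)\le\theta+Ax$, and so $\lambda\le k(\ell+\dl^+)$.

\subsection*{Lower bound for short curves}
Suppose $\ell+\dl^+\le\ep$. We may assume $\dl^+\le\kappa\ell$ for a small
constant $\kappa$, since otherwise there is nothing to prove. We show that
$\lambda\ge c\ell$ for a small constant $c$. The constants are chosen in the
order $\ep_1,c,\kappa,\ep$.

Let $\dhat=\min\dhat^\pm$ and $\rho=\max\rho^\pm$, so that
$\phi=\dhat\tanh\rho$. Then $\dhat=\dl^+(1+O(\ell^2))$. Indeed, if
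$\dhat^-<\dhat^+$ then $\dl^-\lesssim\ell$, and the estimate in (I) applies. The
second equation in \eqref{e:parts} gives $-|a|\le T\le4\rho/\ell+|a|$. Since
$\rho(1-\tanh\rho)$ is bounded,
\[
 \dhat\,|T|\le\phi T+\dhat(1-\tanh\rho)T+2\dhat|a|
 \le\phi T+C\dl^+/\ell+C\dl^+|a| .
\]
Combine this with \eqref{e:err}, the first equation in \eqref{e:parts}, and the
bound $\hat f_+\le4\dl^+/\ell$. We obtain
\[
 (1-C\ell^2)\,\theta\le\hat f_--\ell a+C\dl^+/\ell+C\dl^+|a| .
\]
For small $\kappa$ the last term is at most $\ell|a|/2$. In particular $\theta$
is bounded, so $\theta\lesssim A$. Therefore
\[
 \theta+\ell a_+/2\le\hat f_-+C\dl^+/\ell+C\ell^2A+E,
\]
where $E=C\ell\dl^-$ in case (I) and $E=0$ in case (II). If
$\kappa\le c\le1/C$, then $f_+(c\ell)\ge\dl^+/(c\ell)\ge C\dl^+/\ell$. So the
required inequality $\theta+Ac\ell\le f_+(c\ell)+f_-(c\ell)$ will follow from
\begin{equation}\label{e:slack}
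 E+(C\ell+c)\,\ell A\le\ell a_+/2+f_-(c\ell)-\hat f_- .
\end{equation}

In case (II), $f_-(c\ell)-\hat f_-\ge-2c\ell/\ep_1$ and $a\asymp A\gtrsim1$. So
\eqref{e:slack} holds for small $c$ and $\ep$. In case (I), put $u=\dl^-/\ell$
and $G=\min\{u,1/u\}$. For $c\le1/4$,
\[
 f_-(c\ell)-\hat f_-\ge2\arctan4u-2\arctan2u\gtrsim G .
\]
On the other hand, $\ell\dl^-\le(\ell+\dl^-)^2G$ and
$\ell A\lesssim\ell a_++\min\{\ell,u\}\le\ell a_++G$. So \eqref{e:slack} holds
for small $\ep_1$, $c$ and $\ep$.

\subsection*{Lower bound for the remaining curves}
Suppose $\ell+\dl^+>\ep$. We may assume that $\dl^+$ is smaller than any
prescribed constant, so that $\ell\gtrsim1$. We must show that
$\lambda\gtrsim1$. By \eqref{e:minsky}, $\Sigma\lesssim1$, and hence
$A\lesssim1$.

Lemma~\ref{l:twist}(a) gives $\theta+A\le C\dl^-$ whenever $\dl^-$ is below some
constant $\eta'$. We may take $\eta'\le\min\{1,1/C\}$. For such $\dl^-$ we get
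$f_-(\eta')\ge\dl^-/\eta'\ge\theta+A\eta'$, and so $\lambda\ge\eta'$.

Now suppose $\dl^-\ge\eta'$. By \eqref{e:minsky} and Lemma~\ref{l:twist}(c), we
have $d_\a(m^+,\b^-)\lesssim1$. The $m^+$-geodesic $\a$ meets the thick part.
Apply Lemma~\ref{l:twist}(b) there, to an arc of the length $\eta$ provided by
Lemma~\ref{l:fold}(b). This gives
\[
 \theta\le\dl^+d_\a(m^+,\b^+)+O(\dl^+)\le\pi-\eta+O(\dl^+)\le\pi-\eta/2 .
\]
Since $f_-(x)\ge\pi-2x/\eta'$, we have $\theta+Ax\le f_-(x)$ for a small
constant $x$. This completes the proof of \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}(iii)]
The estimate for $m^-$ is Lemma~\ref{l:twist}(c). Suppose that $\dl^+/\lb$ is
sufficiently small. Then $\lb^+\asymp\lb$, and (ii) forces $\lambda>0$, so
$\theta<2\pi$. By \eqref{e:minsky} and the estimate for $m^-$, we get
$d_\a(m^+,\b^-)\lesssim1/\lb\asymp1/\lb^+$.

Otherwise $\dl^+\gtrsim\lb^+$, and Lemma~\ref{l:twist}(b) gives
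$d_\a(m^+,\b^+)\lesssim1/\lb^+$. If in addition $\theta<2\pi$, then
$d_\a(\b^+,\b^-)<2\pi/\dl^+\lesssim1/\lb^+$, so the same bound holds with $\b^-$
in place of $\b^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
By Theorems~\ref{t:A} and~\ref{t:rafi} and (H1), $d_\TT(Z^\pm,X^\pm)$ is
bounded. So the two quasi-Fuchsian groups are conjugate by a uniformly
quasiconformal map. Such a conjugacy extends to an equivariant, uniformly
bi-Lipschitz map of $\HH^3$; see \cite{Mc1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:C}]
By Brock's theorems \cite{Bro} and the distance formula of \cite{MM2}, we have
$1+d_{\rm WP}(X,X')\asymp1+\sum_Y[d_Y(X,X')]_K$ for all $X,X'\in\TT(S)$ and any
large threshold $K$. For $(X,X')=(m^+,m^-)$, these quantities are also
comparable to $1+\operatorname{vol}(\operatorname{core}Q)$. The first comparison
in the theorem now follows from Theorem~\ref{t:A}(i).

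By (H2), $m^\pm\in\mathcal B_R(\b^\pm)$ for large $R$. This gives one half of the
second comparison. For the other half, let $X\in\mathcal B_R(\b^+)$ and
$X'\in\mathcal B_R(\b^-)$. By the collar lemma, their Bers decompositions have
bounded intersection with $\b^+$ and $\b^-$ respectively. Fix a domain $Y$. If
$e(1)\le1$, then $d_Y(p_Y^+,p_Y^-)\lesssim1$ by Lemma~\ref{l:surgery}(c).
Otherwise Lemma~\ref{l:geod} places both $p_Y^+$ and $p_Y^-$ near a geodesic
between the projections of $X$ and $X'$. In either case
\[
 d_Y(p_Y^+,p_Y^-)\le d_Y(X,X')+O(1).
\]
Summing over $Y$ with a large threshold completes the proof.
\end{proof}

\end{document}
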